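\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\hh}{\hat h}
\newcommand{\hfull}{\mathbf{h}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
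\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Small points near subgroup schemes of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The relative Manin--Mumford theorem of Gao--Habegger \cite{GH}, which completes a program begun by Masser--Zannier, concerns a subvariety $X$ generating an abelian scheme of relative dimension $g$. It says that torsion points are not Zariski dense in $X$ if $\dim X<g$.

Two stronger statements are expected. Pink's conjecture \cite{Pin} replaces the torsion points by the union of all flat subgroup schemes of codimension greater than $\dim X$. The relative Bogomolov conjecture of Dimitrov--Gao--Habegger \cite{DGH} replaces them by the points of small N\'eron--Tate height. DeMarco--Mavraki \cite{DM2} achieved both replacements at once for curves in fibered powers of an elliptic surface. Their theorem is closely related to a conjecture of Zhang \cite[\S4]{Zha} on the regulators of specialized sections.

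This paper proves such a combined theorem for non-anomalous subvarieties of any dimension in arbitrary abelian schemes over $\Qbar$. The bound on the codimension is the optimal one. The only subgroup schemes left out are those whose quotient has Picard number one. As an application, we prove Zhang's conjecture in every rank for independent sections of a non-isotrivial family of Picard number at least two.

\subsection{A Zilber--Pink problem for small points}

Let $S$ be a smooth quasi-projective variety over $\Qbar$, and let $\pi:\CA\to S$ be an abelian scheme of relative dimension $g$. We assume that all endomorphisms of the geometric generic fiber are defined over $S$, which holds after a finite \'etale base change. Write $\rho(\CA)$ for the Picard number of the geometric generic fiber.

Fix a symmetric and relatively ample line bundle $L$ on $\CA$, with fiberwise N\'eron--Tate height $\hh$. Fix a morphism $S\to\PP^n$, for instance an immersion, and let $h_S\geq0$ be the resulting Weil height. For an abelian subscheme $\CB\subset\CA$ and a point $P\in\CA_s(\Qbar)$, put
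$$
\dist(P,\CB)=\inf_{Q\in\CB_s(\Qbar)}\hh(P-Q).
$$
This vanishes on every torsion translate of $\CB_s$. A subvariety $X\subset \CA$ is said to \emph{generate} $\CA$ if $\bigcup_{n\in\ZZ}[n]X$ is Zariski dense in $\CA$.

\begin{problem}\label{problem}
Let $X$ be a subvariety generating $\CA$. Do there exist $\epsilon>0$ and a dense Zariski open subset $U\subset X$ such that
$$\dist(P,\CB)\geq\epsilon$$
for all $P\in U(\Qbar)$ and all abelian subschemes $\CB$ with $\codim\CB>\dim X$?
\end{problem}

In general there are infinitely many $\CB$, and the point is that $\epsilon$ and $U$ must not depend on $\CB$.

DeMarco--Mavraki \cite{DM2} answer the problem when $X$ is a curve and $\CA$ is a fibered power of a non-isotrivial elliptic surface. For the single subscheme $\CB=0$ in a fibered product of elliptic schemes, it was answered by DeMarco--Mavraki \cite{DM1} for curves and by K\"uhne \cite{Kuh} in every dimension. For points lying exactly on subgroup schemes, we refer to Barroero--Capuano \cite{BC} in the case of curves, and to Ge \cite{Ge} and Barroero--Capuano--Ge--Tropeano \cite{BCGT} in higher dimension. For a fixed abelian variety, neighborhoods of subgroups were studied by R\'emond, Viada and Habegger; see for example \cite{Via,Hab}.

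\subsection{A uniform gap around subgroup schemes}

Let $X$ generate $\CA$, and let $\CB$ be an abelian subscheme. Choose a polarization of $\CA/\CB$. Denote by $d(\CB)$ the dimension of the image of the map
$$
P\longmapsto\big((\CA/\CB)_{\pi(P)},\ P \bmod\CB\big)
$$
from $X$ to the moduli space of polarized abelian varieties with a marked point. We call $X$ \emph{non-anomalous} if
$$
d(\CB)\geq\min\{\dim X,\ \codim\CB\}\qquad\text{for all }\CB.
$$
This is the analogue of the hypothesis in Habegger's bounded height theorem \cite{Hab}. If $\CA$ has no non-zero isotrivial abelian subscheme, then every curve generating $\CA$ is non-anomalous.

The main theorem is as follows.

\begin{thm}[uniform gap]\label{main}
Let $X$ be a non-anomalous subvariety generating $\CA$. Then there exist $\epsilon>0$ and a dense Zariski open subset $U\subset X$ such that
$$
\dist(P,\CB)\ \geq\ \epsilon\,\big(1+\hh(P)+h_S(\pi(P))\big)
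$$
for all $P\in U(\Qbar)$ and all abelian subschemes $\CB$ with $\codim\CB>\dim X$ and $\rho(\CA/\CB)\geq2$.
\end{thm}

Nothing is assumed about the endomorphisms of $\CA$. The condition $\rho(\CA/\CB)\geq2$ holds as soon as $\CA/\CB$ is not simple, so we obtain the following.

\begin{cor}\label{cor main}
Problem \ref{problem} has a positive answer for non-anomalous $X$, provided that no simple factor of $\CA$ of relative dimension greater than $\dim X$ has Picard number one. In particular, this is so if all simple factors have relative dimension at most $\dim X$.
\end{cor}

For anomalous subvarieties we treat points of bounded height. For an abelian variety $A$, let $m(A)$ be the least integer $m$ such that some ample class in $\NS(A)\otimes\RR$ is a sum of nef real classes whose Hermitian forms have rank at most $m$. For an abelian scheme, we apply this to the geometric generic fiber. We have $m(A)=1$ for elliptic curves, for CM abelian varieties, and for polarized abelian varieties with real multiplication by a field of degree $\dim A$.

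\begin{thm}[bounded height]\label{main bounded}
Let $X$ be any subvariety generating $\CA$. Assume that every simple quotient $\CA/\CB$ satisfies $d(\CB)=0$ or $d(\CB)\geq m(\CA/\CB)$. Then for every $H>0$ there exist $\epsilon>0$ and a dense Zariski open subset $U\subset X$ such that $\dist(P,\CB)\geq\epsilon$ for all $P\in U(\Qbar)$ with $\hh(P)\leq H$ and all $\CB$ with $\codim\CB>\dim X$.
\end{thm}

The assumption is automatic if $m=1$ for all simple factors of $\CA$.

These results do not settle Problem \ref{problem} completely. Theorem \ref{main} says nothing about quotients of Picard number one, and Theorem \ref{main bounded} needs the bound $H$.

\subsection{Regulators of specializations}

Let $x_1,\dots,x_k\in\CA(S)$. We call these sections \emph{independent} if the image of $(x_1,\dots,x_k)$ generates the fibered power $\CA^k$. For simple $\CA$, this means linear independence over $\End(\CA)$. For $s\in S(\Qbar)$, let
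$$0\leq\lambda_1(s)\leq\dots\leq\lambda_k(s)$$
be the eigenvalues of the matrix of N\'eron--Tate pairings $\big(\langle x_i(s),x_l(s)\rangle\big)_{i,l}$.

\begin{thm}[eigenvalues of the height pairing]\label{regulator}
Assume that the moduli map of every simple quotient of $\CA$ is generically finite onto its image. Let $x_1,\dots,x_k$ be independent sections, and let $1\leq j\leq k$.
\begin{enumerate}[(1)]
\item Assume $jg>\dim S$. If $j=1$, assume also $\rho(\CA)\geq2$. Then there is $\epsilon>0$ such that $\lambda_j(s)\geq\epsilon(1+h_S(s))$ on a dense Zariski open subset of $S$.
\item If $jg\leq\dim S$, then $\lambda_j$ vanishes on a Zariski dense subset of $S(\Qbar)$.
\end{enumerate}
\end{thm}

Suppose that $S$ is a curve, so that the assumption on $\CA$ only excludes isotrivial factors. Zhang \cite[\S4]{Zha} conjectured that the regulator $\lambda_1(s)\cdots\lambda_k(s)$ is bounded away from $0$ outside a finite set, when $\CA$ is simple and $g\geq2$; see also \cite[\S9]{Ge}. For independent sections and $\rho(\CA)\geq2$, the theorem gives the stronger bound
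$$
\det\big(\langle x_i(s),x_l(s)\rangle\big)\geq\epsilon^k(1+h_S(s))^k
$$
for all but finitely many $s$. If $\rho(\CA)=1$, it shows that at most one eigenvalue can be small. For $g=1$ this recovers the result of \cite{DM2}.

\subsection{Idea of proof}

An abelian subscheme $\CB$ determines an orthogonal projector in $\End(\CA)\otimes\RR$, and thus a nef class. The projectors form a compact set. As in Habegger \cite{Hab} and DeMarco--Mavraki \cite{DM2}, it is therefore enough to prove a gap for each \emph{real} projector $p$. A real projector need not come from any quotient of $\CA$. Put $r=\dim X$.

\paragraph*{Step 1: Rank of semipositive Betti forms.}
Every real class $M$ has a Betti form $\omega_M$ on $X$. For nef $M$ we show that its generic rank is $\min\{r,\rk M\}$. For an ample rational class this is due to Gao \cite{Gao2}, and we follow his use of the mixed Ax--Schanuel theorem.

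\paragraph*{Step 2: Rank of indefinite Betti forms.}
We prove the same formula when $M$ is indefinite. The null leaves of $\omega_M$ are then no longer fibers of a Betti map. We show that they are still cut out by rational functions on the uniformizing space. The construction separates holomorphic and antiholomorphic variables, a device that goes back to Calabi \cite{Cal} and was applied to Betti maps in \cite{ACZ,Kuh,DM2}.

\paragraph*{Step 3: Bound the heights.}
Step 1 gives a height inequality for $p$. Hence a generic sequence which is small for $p$ has bounded height, and along it the heights attached to the classes $M$ are Lipschitz in $M$ with a uniform constant.

\paragraph*{Step 4: Equidistribution for real classes.}
This uniformity lets us pass from rational classes to real classes in the variational principle of Szpiro--Ullmo--Zhang \cite{SUZ}, in the form given by Yuan \cite{Yua} and Yuan--Zhang \cite{YZ}.

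\paragraph*{Step 5: Compare the measures.}
The hypothesis on the Picard number gives a splitting $p=p_1+p_2$. A sequence that is small for $p$ is small for every $ap_1+bp_2$ with $a,b>0$, so all these classes have the same equilibrium measure. This comparison is the one used in \cite{DM1,Kuh} for products of elliptic curves. We observe that it forces an indefinite member of the pencil to have a degenerate Betti form, which Step 2 forbids.

\subsection{Notation and terminology}

\begin{enumerate}[(1)]
\item Varieties and subvarieties are irreducible. We fix an embedding $\Qbar\subset\CC$.
\item A sequence of points of a variety is \emph{generic} if each proper closed subset contains only finitely many terms. A statement holds \emph{generically} if it holds at all $\Qbar$-points of some dense Zariski open subset. A variety over $\Qbar$ has countably many closed subsets. Hence a function $F\geq0$ on its $\Qbar$-points is generically bounded below by a positive constant if and only if there is no generic sequence along which $F\to0$.
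\item A point of $S(\CC)$ is \emph{very general} if it avoids a suitable countable union of proper real-analytic subsets. This union always includes all proper subvarieties defined over $\Qbar$.
\end{enumerate}

\section{Real N\'eron--Severi classes}

In this section we reduce to the case of a section and set up the linear algebra of real classes.

\subsection{Sections and their moduli}\label{sec sections}

Let $X$ generate $\CA$. Replace $S$ by a connected finite \'etale cover of a smooth affine open subset of $X$, and pull back $\CA$, $L$ and $h_S$. This does not change the abelian subschemes, the numbers $d(\CB)$, or the statements to be proved. We may therefore assume from now on that:
\begin{itemize}
\item $X$ is the image of a section $x\in\CA(S)$, and $x$ lies in no proper algebraic subgroup of the geometric generic fiber;
\item the group scheme $\CA[3]$ is constant.
\end{itemize}
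By Silverberg \cite{Sil}, the second condition already implies that all geometric endomorphisms are defined over $S$. It passes to every quotient $\CA/\CB$. Thus, after choosing a polarization, we get a morphism
$$\iota_\CB:S\lra\mathfrak A_\CB$$
to a universal abelian variety with level $3$ structure, classifying $(\CA/\CB,\ x\bmod\CB)$. We have $d(\CB)=\dim\iota_\CB(S)$. Throughout, we write
$$r=\dim S,\qquad \hfull(s)=1+\hh(x(s))+h_S(s).$$

\subsection{Classes, projectors and heights}\label{sec classes}

Let $N$ be the subspace of $\End(\CA)\otimes\RR$ fixed by the Rosati involution of $L$. It is canonically the real N\'eron--Severi group of the generic fiber, with $L$ corresponding to $1$; see \cite[Ch.~5]{BL}.

An element $M\in N$ acts on $\Lie\CA_s$ for $s\in S(\CC)$, and it is self-adjoint for the Hermitian form $H_1$ of $L$. The Hermitian form of $M$ is $H_M(v,v')=H_1(Mv,v')$. We write $\rk M$, $\ker M$ and $\|M\|$ for the rank, kernel and operator norm on $\Lie\CA_s$. We write $M\geq0$ or $M>0$ if $H_M$ is semipositive or positive. Since $M$ acts on the local system $H_1(\CA_s,\RR)$, its eigenvalues do not depend on $s$. The same holds for the dimensions of all subspaces considered below, so we often omit $s$.

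A \emph{projector} is an element $p\in N$ with $p^2=p$. The spectral projectors of any $M\in N$ are polynomials in $M$, and so they lie in $N$. For a projector $p$, put
$$
N_p=pNp=\{M\in N:\ker p\subset\ker M\},\qquad \rho(p)=\dim_\RR N_p .
$$
The projectors form a compact subset of $N$. The integers $\rk p$ and $\rho(p)$ are traces of idempotent operators depending continuously on $p$, so they are locally constant.

For an abelian subscheme $\CB$, the orthogonal projector $e_\CB$ onto $\Lie\CB$ lies in $N$. Put $p_\CB=1-e_\CB$. By Poincar\'e reducibility, $N_{p_\CB}$ consists of the pull-backs of the real classes on $\CA/\CB$. Hence
\begin{equation}\label{eq pB}
\rk p_\CB=\codim\CB,\qquad\rho(p_\CB)=\rho(\CA/\CB).
\end{equation}

For $s\in S(\Qbar)$, the algebra $\End(\CA)\otimes\RR$ acts on $\CA_s(\Qbar)\otimes\RR$. The N\'eron--Tate pairing is positive definite on this space, and the Rosati involution is the adjoint. Define
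$$\hh_M(P)=\langle MP,P\rangle,\qquad M\in N,$$
normalized so that $\hh_1=\hh$. For rational $M$, this is the N\'eron--Tate height of the corresponding symmetric $\QQ$-line bundle.

\begin{lem}\label{heights}
Let $M,M'\in N$.
\begin{enumerate}[(1)]
\item If $M\geq0$, then $\hh_M\geq0$. In general, $|\hh_M|\leq\|M\|\,\hh$.
\item If $M,M'\geq0$ and $\ker M\subset\ker M'$, then $\hh_{M'}\leq C\hh_M$ for a constant $C$.
\item We have $\dist(P,\CB)\geq\hh_{p_\CB}(P)$.
\item If $r=0$, $M\geq0$ and $M\neq0$, then $\hh_M(x)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $M\geq0$, then $M=B^2$ for some $B\in N$, and $\hh_M(P)=\hh(BP)\geq0$. Apply this to $\|M\|\pm M$ to get (1), and to $CM-M'$ with $C$ large to get (2). For (3), if $Q\in\CB_s(\Qbar)$, then $\hh_{p_\CB}(P)=\hh_{p_\CB}(P-Q)\leq\hh(P-Q)$. In (4), $\CA$ is an abelian variety and no non-zero endomorphism sends $x$ to a torsion point. So $B\mapsto Bx$ is injective on $\End(\CA)\otimes\RR$.
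\end{proof}

The following is a version of non-anomaly adapted to one projector.

\begin{defn}
For a projector $p$ and an abelian subscheme $\CB$, put
$$c_p(\CB)=g-\dim(\ker p+\Lie\CB).$$
We call $p$ \emph{admissible} if $\rk p>r$ and $d(\CB)\geq\min\{r,c_p(\CB)\}$ for every $\CB$.
\end{defn}

Since $c_p(\CB)\leq\codim\CB$, every projector of rank greater than $r$ is admissible when $X$ is non-anomalous. If an admissible projector exists, then taking $\CB=0$ gives $d(0)=r$.

\begin{lem}\label{linear algebra}
Let $p$ be admissible and $M\in N_p$. Then for every $\CB$,
$$d(\CB)+\dim M(\Lie\CB)\geq\min\{r,\rk M\}.$$
\end{lem}

\begin{proof}
As $\ker p\subset\ker M$, we have
$$\rk M-\dim M(\Lie\CB)=g-\dim(\ker M+\Lie\CB)\leq c_p(\CB).$$
This proves the lemma if $d(\CB)\geq c_p(\CB)$. Otherwise $d(\CB)\geq r$.
\end{proof}

\section{Preliminaries on Betti forms and adelic line bundles}

This section recalls the two external inputs of the proof: the mixed Ax--Schanuel theorem, and the intersection theory of adelic line bundles.

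\subsection{Uniformization and Betti forms}\label{sec betti}

Let $\Delta\subset S(\CC)$ be a coordinate ball, with coordinates $s_1,\dots,s_r$. Over $\Delta$, identify $H_1(\CA_s,\QQ)$ with a fixed vector space $V$. Let $\psi$ be the symplectic form on $V$ given by $L$. For $M\in N$, put $\psi_M(v,v')=\psi(Mv,v')$. This form is alternating.

Let $F_s$ be the kernel of $V_\CC\to\Lie\CA_s$. We identify $\Lie\CA_s$ with the conjugate subspace $\ol F_s$. Both $F_s$ and $\ol F_s$ are Lagrangian and stable under $N$, so they are isotropic for every $\psi_M$. After scaling $\psi$ by a non-zero real number, we have $H_M(v,v')=i\,\psi_M(v,\ol{v'})$ on $\ol F_s$.

View the Siegel space $\mathfrak H_g$ as a set of Lagrangian subspaces $F\subset V_\CC$. The universal cover of $\mathfrak A=\mathfrak A_0$ (more precisely, of the relevant component) is then the space of affine subspaces
$$\CX=\{\,b+F\ :\ b\in V_\RR,\ F\in\mathfrak H_g\,\}.$$
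In the usual coordinates it is $\CC^g\times\mathfrak H_g$, with its usual algebraic structure. Let $u:\CX\to\mathfrak A(\CC)$ be the covering map. Lift $\iota_0|_\Delta$ to a holomorphic map
$$\wt x:\Delta\lra\CX,\qquad \wt x(s)=b(s)+F_s .$$
The real-analytic map $b:\Delta\to V_\RR$ is the Betti map of $x$.

For $F,F'\in\mathfrak H_g$, the form $i\psi(v,\ol v)$ is definite of opposite signs on $F$ and $\ol{F'}$. Therefore $V_\CC=F\oplus\ol{F'}$. It follows that for $w,w'\in\CX$, the intersection $w\cap\ol{w'}$ is a single point
$$\beta(w,w')\in V_\CC .$$
It is a rational function of $(w,\ol{w'})$ with no poles on $\CX\times\CX$. In particular, it is holomorphic in $w$ and antiholomorphic in $w'$. If $w=\wt x(s)$, then
\begin{equation}\label{eq vertical}
\beta(w,w)=b(s),\qquad \beta(w+v,w)=b(s)+v\quad\text{for }v\in\ol F_s .
\end{equation}
We regard $\Lie\CA_s=\ol F_s$ as a subspace of $T_w\CX$ by means of these translations.

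The derivative of $\beta(w,\wt x(s))$ in $w$ takes values in $\ol F_s$. Hence the $(1,0)$-part of $db$ is a complex linear map
$$\eta=\partial b:\ T_sS\lra\Lie\CA_s .$$
The \emph{Betti form} $\omega_M$ is the real $(1,1)$-form on $S(\CC)$ associated with the Hermitian form $H_M(\eta\xi,\eta\xi')$ on $T_sS$. It is real-analytic, and it is linear in $M$. We write $\rk\omega_M$ for the maximal rank of this Hermitian form. The maximum is attained outside a proper real-analytic subset of $S(\CC)$.

\subsection{The mixed Ax--Schanuel theorem}

The group $V\rtimes\mathrm{GSp}(V)$ acts on $V_\CC$ by affine maps, and together with $\CX$ it forms a connected mixed Shimura datum. A \emph{weakly special} subset of $\CX$ is an orbit
$$\CW=G(\RR)^+w_1,\qquad w_1\in\CY,$$
where $(Q,\CY)$ is a connected mixed Shimura subdatum and $G$ is a connected normal $\QQ$-subgroup of $Q$. Such a subset is a complex submanifold, and it is algebraic. Each non-empty fiber of $u(\CY)$ over the moduli space is a finite union of torsion translates of abelian subvarieties of real dimension $\dim(Q\cap V)$. For these facts, see \cite[\S5]{Gao2}.

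\begin{thm}[{Gao \cite[Thm.~3.5]{Gao1}}]\label{AS}
Let $Z\subset\CX$ be a connected, locally closed complex submanifold. Let $Z^\alg$ be the smallest irreducible algebraic subset of $\CX$ containing $Z$. Then there is a weakly special subset $\CW\supset Z^\alg$ with
$$\dim Z^\alg+\dim u(Z)^\Zar\geq\dim Z+\dim\CW .$$
\end{thm}

The theorem is usually stated for closed irreducible analytic subsets. To obtain the form above, apply it to an irreducible component of $Z^\alg\cap u^{-1}(u(Z)^\Zar)$ containing $Z$.

We use it through the next lemma.

\begin{lem}\label{transcendence}
Assume $d(0)=r$. Let $s\in\Delta$ be very general, and put $w=\wt x(s)$. Let $\Phi:\CX\to\CC^n$ be a rational map without poles. Let $Z\subset\Delta$ be a connected, locally closed complex submanifold through $s$ on which $\Phi\circ\wt x$ is constant. Then there is an abelian subscheme $\CB$ such that
$$r-\dim Z\ \geq\ d(\CB)+\rk\big(d\Phi_w|_{\Lie\CB_s}\big).$$
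The meaning of ``very general'' does not depend on $\Phi$ or $Z$.
\end{lem}

\begin{proof}
It is enough that $s$ lie on no proper subvariety defined over $\Qbar$. Then $\CA_s$ is a base change of the generic fiber. So $x(s)$ lies in no proper algebraic subgroup of $\CA_s$, and each abelian subvariety of $\CA_s$ is the fiber of an abelian subscheme. Moreover, the fiber of every $\iota_\CB$ through $s$ has dimension $r-d(\CB)$, and $\wt x$ is an immersion at $s$. Shrink $Z$ and identify it with $\wt x(Z)$.

Let $\CW$ be given by Theorem \ref{AS}, with data $(Q,\CY,G)$. The description of $u(\CY)$ and the property of $x(s)$ give $V\subset Q$. The subspace $V'=G\cap V$ is stable under $Q$, so it is a rational Hodge substructure at $s$. Let $\CB$ be the corresponding abelian subscheme.

We claim that $G$ acts trivially on the affine space $V/V'$. Normality gives $[G,V]\subset V'$, so $G$ acts by translations. The resulting homomorphism $G\to V/V'$ factors through $G/V'$. This group is normal in the reductive group $Q/V$, so it is reductive, and it has no non-trivial homomorphism to a vector group. This proves the claim.

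By the claim, all points of $\CW$ have the same image as affine subspaces of $(V/V')_\CC$. Hence $\iota_\CB$ is constant on $Z$, and therefore on its Zariski closure in $S_\CC$. This gives
$$\dim u(Z)^\Zar\leq r-d(\CB).$$

Let $\kappa$ be the rank in the statement. The manifold $\CW$ contains $w+V'_\RR$, whose tangent space is $\Lie\CB_s$. So $d(\Phi|_\CW)$ has rank at least $\kappa$ at $w$. The irreducible set $Z^\alg$ passes through $w$ and lies in a fiber of $\Phi|_\CW$. Hence
$$\dim Z^\alg\leq\dim\CW-\kappa .$$
Insert these two bounds in Theorem \ref{AS}.
\end{proof}

\subsection{Adelic line bundles}\label{sec adelic}

Choose a totally imaginary number field $K\subset\Qbar$ over which $S$, $\CA$, $L$, $x$ and all endomorphisms are defined. For an adelic $\QQ$-line bundle $\ol A$ on $S$, denote by $\wt A$ its geometric part and by $h_{\ol A}$ its height. We need the following results of Yuan--Zhang \cite{YZ}. We ignore fixed positive factors coming from normalizations.

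\begin{enumerate}[(Y1)]
\item \emph{Invariant extensions} \cite[\S6.1, \S6.2]{YZ}. For rational $M\in N$, the symmetric rigidified $\QQ$-line bundle of class $M$ has a unique integrable adelic extension on which $[2]^*$ acts as $4$. Let $\ol L_M$ be its pull-back by $x$. Then $\ol L_M$ is linear in $M$, and it is nef for $M>0$. Its height is $\hh_M\circ x$, and its Chern form on $S(\CC)$ is $\omega_M$.

\item \emph{Integration formulas} \cite[\S3.6, Lem.~5.4.4]{YZ}. For rational $M_1,\dots,M_r$,
$$\wt L_{M_1}\cdots\wt L_{M_r}=\int_{S(\CC)}\omega_{M_1}\wedge\dots\wedge\omega_{M_r},$$
and the integral converges absolutely. Let $f$ be a smooth real function on $S(\CC)$ which is constant outside a compact set. Let $\ol\CO(f)$ be the trivial bundle with $\|1\|=e^{-f}$ at the chosen complex place, and with the trivial metric elsewhere. It is a difference of two nef adelic line bundles, and
$$\ol L_{M_1}\cdots\ol L_{M_r}\cdot\ol\CO(f)=\int_{S(\CC)}f\,\omega_{M_1}\wedge\dots\wedge\omega_{M_r}.$$

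\item \emph{Siu's inequality} \cite[Thm.~5.2.2]{YZ}. Let $\ol A,\ol B$ be nef. If $\wt A^r>r\wt A^{r-1}\wt B$, then $\wt A-\wt B$ is big. If $\ol A^{r+1}>(r+1)\ol A^r\ol B$, then $\ol A-\ol B$ is big.

\item \emph{Height inequalities} \cite[Thm.~5.3.7]{YZ}. If $\ol A$ is big, then $h_{\ol A}\geq0$ generically. If $\wt A$ is big, then there are constants $c,C>0$ such that $h_{\ol A}\geq c\,h_S-C$ generically.
\end{enumerate}

Intersection numbers involving $\ol L_M$ are polynomials in $M$, and we extend them to real $M$ by continuity. The formulas in (Y2) remain valid. Moreover $\ol L_M^{r+1}\geq0$ for all real $M\geq0$. We will apply (Y3) and (Y4) to rational classes only.

\section{The gap for real classes}

In this section we prove the following theorem and deduce Theorem \ref{main} from it.

\begin{thm}[gap for a real projector]\label{gap}
Let $p$ be an admissible projector with $\rho(p)\geq2$. Then there is $\epsilon>0$ such that $\hh_p(x(s))\geq\epsilon\,\hfull(s)$ generically.
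\end{thm}

The case $r=0$ is Lemma \ref{heights}(4). In Steps 1--5 we assume $r\geq1$, and we fix an admissible projector $p$.

\subsection{Step 1: Rank of semipositive Betti forms}

\begin{prop}\label{rank nef}
If $M\in N_p$ and $M\geq0$, then $\rk\omega_M=\min\{r,\rk M\}$.
\end{prop}

\begin{proof}
The inequality $\leq$ is clear. Let $s\in\Delta$ be very general, so that $\omega_M$ has maximal rank near $s$. Put $w=\wt x(s)$.

Since $M\geq0$, the kernel of $\omega_M$ is $\ker(M\eta)$. The differential of the real map $Mb:\Delta\to V_\RR$ is
$$\xi+\ol\xi\longmapsto M\eta\xi+\ol{M\eta\xi},$$
and it has the same kernel. Thus, near $s$, the fiber $Z$ of $Mb$ through $s$ is a submanifold with complex tangent spaces. So it is a complex submanifold, of dimension $r-\rk\omega_M$.

Define $\Phi(w')=M\beta(w',w)$ for $w'\in\CX$. Let $s'\in Z$, and write $\beta'=\beta(\wt x(s'),w)$. Then
$$
M\beta'-Mb(s)=M(\beta'-b(s))\in\ol F_s,\qquad
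M\beta'-Mb(s)=M(\beta'-b(s'))\in F_{s'} .
$$
As $F_{s'}\cap\ol F_s=0$, the map $\Phi\circ\wt x$ is constant on $Z$. By \eqref{eq vertical}, we have $d\Phi_w(v)=Mv$ for $v\in\Lie\CA_s$. Lemma \ref{transcendence} now gives an abelian subscheme $\CB$ with
$$\rk\omega_M\geq d(\CB)+\dim M(\Lie\CB).$$
We conclude by Lemma \ref{linear algebra}.
\end{proof}

\subsection{Step 2: Rank of indefinite Betti forms}

We first construct rational first integrals for the null leaves of an arbitrary Betti form. Write $\eta_j=\eta(\partial/\partial s_j)$.

\begin{lem}\label{first integrals}
Let $M\in N$. Let $s\in\Delta$ be a point where $\omega_M$ has maximal rank, and put $w=\wt x(s)$. Then there is a rational map $\Phi:\CX\to\CC^r$ without poles such that:
\begin{enumerate}[(1)]
\item $\Phi\circ\wt x$ has constant rank $\rk\omega_M$ near $s$;
\item $d\Phi_w(v)=-2i\,\big(H_M(v,\eta_j)\big)_{1\leq j\leq r}$ for $v\in\Lie\CA_s$.
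\end{enumerate}
\end{lem}

\begin{proof}
For $w'\in\CX$ and $t\in\Delta$, write
$$\beta=\beta(w',\wt x(t)),\qquad\beta_0=\beta(w,\wt x(t)).$$
Let $\ol\partial_j$ denote differentiation in $\ol t_j$, and let $D$ be any holomorphic derivative in $w'$. Put
$$
\Phi_j(w',t)=\psi_M\big(\beta-\beta_0,\ \ol\partial_j\beta+\ol\partial_j\beta_0\big).
$$
For fixed $t$, this is a rational function of $w'$ without poles.

Both $\beta-\beta_0$ and $D\beta$ lie in $\ol F_t$, which is isotropic for $\psi_M$. So $\psi_M(\beta-\beta_0,D\beta)=0$ identically in $(w',t)$. Applying $\ol\partial_j$ gives
$$\psi_M(\beta-\beta_0,\ D\ol\partial_j\beta)=\psi_M(D\beta,\ \ol\partial_j\beta-\ol\partial_j\beta_0).$$
Since $D\beta_0=0$, we obtain
\begin{equation}\label{eq DPhi}
D\Phi_j=\psi_M(D\beta,\ \ol\partial_j\beta+\ol\partial_j\beta_0)+\psi_M(\beta-\beta_0,\ D\ol\partial_j\beta)
=2\,\psi_M(D\beta,\ \ol\partial_j\beta).
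\end{equation}

Define $\Phi(w')=(\Phi_j(w',s))_j$. At a point with $w'=\wt x(t)$ we have $\ol\partial_j\beta=\ol{\eta_j(t)}$. Together with \eqref{eq vertical} and \eqref{eq DPhi}, this proves (2).

For (1), consider the matrix
$$A(t',t)=\Big(\frac{\partial}{\partial t'_l}\Phi_j(\wt x(t'),t)\Big)_{l,j},\qquad (t',t)\in\Delta\times\Delta .$$
It is holomorphic in $t'$ and antiholomorphic in $t$. By \eqref{eq DPhi},
$$A(t,t)=-2i\,\big(H_M(\eta_l(t),\eta_j(t))\big)_{l,j}.$$
So its minors of size $\rk\omega_M+1$ vanish on the diagonal. A holomorphic function of $(t',\ol t)$ which vanishes for $t'=t$ is zero. Hence $A(t',s)$ has rank at most $\rk\omega_M$ for all $t'$. Equality holds at $t'=s$, and therefore near $s$.
\end{proof}

\begin{thm}[rank formula]\label{rank}
For every $M\in N_p$, we have $\rk\omega_M=\min\{r,\rk M\}$.
\end{thm}

\begin{proof}
Only the inequality $\geq$ needs a proof. For an abelian subscheme $\CB$, put $M_\CB=Me_\CB M$. This is a semipositive element of $N_p$, of rank $\dim M(\Lie\CB)$. There are countably many $\CB$. So we can choose a very general $s\in\Delta$ at which $\omega_M$ and all the $\omega_{M_\CB}$ have maximal rank.

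Let $\Phi$ be given by Lemma \ref{first integrals}. Near $s$, the fiber of $\Phi\circ\wt x$ through $s$ is a complex submanifold of dimension $r-\rk\omega_M$. By Lemma \ref{transcendence}, there is $\CB$ with
$$\rk\omega_M\geq d(\CB)+\kappa,$$
where $\kappa$ is the rank of the pairing
$$\Lie\CB_s\times T_sS\lra\CC,\qquad(v,\xi)\longmapsto H_M(v,\eta\xi)=H_1(v,e_\CB M\eta\xi).$$
Thus $\kappa$ is the rank of $e_\CB M\eta$. Since
$$H_{M_\CB}(\eta\xi,\eta\xi)=H_1(e_\CB M\eta\xi,\ e_\CB M\eta\xi),$$
this is also the rank of $\omega_{M_\CB}$ at $s$. Proposition \ref{rank nef} gives $\kappa=\min\{r,\dim M(\Lie\CB)\}$. The theorem now follows from Lemma \ref{linear algebra}.
\end{proof}

\subsection{Step 3: Bound the heights}

For $M\in N$, put
$$v(M)=\wt L_M^r=\int_{S(\CC)}\omega_M^r .$$
Suppose $M\geq0$ and $\ker M=\ker p$. Then $\rk M>r$, so $v(M)>0$ by Proposition \ref{rank nef}.

The next lemma is a variant, for real classes, of the height inequalities in \cite{Hab,Ge}.

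\begin{lem}\label{height inequality}
Let $M\geq0$ with $v(M)>0$. Then there are $c,C>0$ such that
$$\hh_M(x(s))\geq c\,\hfull(s)-C$$
generically.
\end{lem}

\begin{proof}
Choose a rational number $\delta>0$ with $\wt L_M^r>2r\delta\,\wt L_M^{r-1}\wt L_1$. Then choose a rational $M'>0$ with $\|M'-M\|\leq\delta$, so close to $M$ that it satisfies the same strict inequality. By (Y3), $\wt L_{M'}-2\delta\wt L_1$ is big. By (Y4), there are $c',C'>0$ such that generically
$$\hh_{M'}(x(s))-2\delta\,\hh(x(s))\geq c'h_S(s)-C'.$$
Lemma \ref{heights}(1) gives $\hh_M\geq\hh_{M'}-\delta\hh$. Hence $\hh_M(x(s))\geq\delta\,\hh(x(s))+c'h_S(s)-C'$ generically.
\end{proof}

\subsection{Step 4: Equidistribution for real classes}

For $s\in S(\Qbar)$, denote by $\mu_s$ the uniform probability measure on its $\mathrm{Gal}(\Qbar/K)$-orbit in $S(\CC)$. For real combinations of sections of an elliptic surface, the following statement appears in \cite{DM2}.

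\begin{prop}\label{equidistribution}
Let $M\geq0$ with $v(M)>0$. Let $\{s_n\}_n$ be a generic sequence in $S(\Qbar)$ with $\hh_M(x(s_n))\to0$. Then
$$\int\varphi\,\mu_{s_n}\lra\frac1{v(M)}\int\varphi\,\omega_M^r$$
for every smooth, compactly supported real function $\varphi$ on $S(\CC)$.
\end{prop}

\begin{proof}
By Lemma \ref{height inequality}, there is a constant $H$ with $\hh(x(s_n))\leq H$ for all $n$. Therefore
\begin{equation}\label{eq lipschitz}
\limsup_{n\to\infty}\hh_{M'}(x(s_n))\leq H\,\|M'-M\|\qquad\text{for all }M'\in N.
\end{equation}

Let $a$ be a real number less than $v(M)^{-1}\int\varphi\,\omega_M^r$, and put $f=\varphi-a$. By (Y2), we have $\ol L_M^r\cdot\ol\CO(f)>0$. Write $\ol\CO(f)=\ol A_1-\ol A_2$ with $\ol A_1,\ol A_2$ nef. Consider the polynomial
$$
T(M',t)=(\ol L_{M'}+t\ol A_1)^{r+1}-(r+1)(\ol L_{M'}+t\ol A_1)^r\cdot t\ol A_2 .
$$
As $t\to0$,
$$T(M,t)=\ol L_M^{r+1}+(r+1)\,t\,\ol L_M^r\cdot\ol\CO(f)+O(t^2).$$
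The constant term is non-negative. So we can fix a rational $t>0$ with $T(M,t)>0$.

For every rational $M'>0$ close enough to $M$, we still have $T(M',t)>0$. Then $\ol L_{M'}+t\ol\CO(f)$ is big by (Y3). By (Y4),
$$\hh_{M'}(x(s_n))+t\int f\,\mu_{s_n}\geq0$$
for all large $n$. With \eqref{eq lipschitz}, this gives
$$t\,\liminf_{n\to\infty}\int f\,\mu_{s_n}\geq-H\,\|M'-M\|.$$
Now let $M'\to M$, keeping $t$ fixed. We get $\liminf\int\varphi\,\mu_{s_n}\geq a$. Letting $a$ increase to the expected limit gives one inequality, and replacing $\varphi$ by $-\varphi$ gives the other.
\end{proof}

\subsection{Step 5: Compare the measures}

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose that the theorem fails. Then there is a generic sequence $\{s_n\}_n$ with $\hh_p(x(s_n))/\hfull(s_n)\to0$. By Lemma \ref{height inequality}, $\hfull(s_n)$ is bounded. Hence $\hh_p(x(s_n))\to0$.

Since $\rho(p)\geq2$, some element of $N_p$ has at least two eigenvalues on the image of $p$. Its spectral projectors give a decomposition
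$$p=p_1+p_2,\qquad p_1p_2=0,$$
with non-zero projectors $p_1,p_2\in N_p$.

Let $a,b>0$. The class $ap_1+bp_2$ is semipositive, with the same kernel as $p$. So its volume is positive, and its height tends to $0$ along $\{x(s_n)\}_n$ by Lemma \ref{heights}(2). Apply Proposition \ref{equidistribution} to this class and to $p$. The two limits agree, so
\begin{equation}\label{eq pencil}
(a\,\omega_{p_1}+b\,\omega_{p_2})^r=\frac{v(ap_1+bp_2)}{v(p)}\ \omega_p^r
\end{equation}
as forms on $S(\CC)$. Both sides are polynomials in $(a,b)$. Hence \eqref{eq pencil} holds for all real $a$ and $b$.

Choose $s\in S(\CC)$ at which $\omega_p$, $\omega_{p_1}$ and $\omega_{p_2}$ have maximal rank. Then $\omega_p$ is positive definite at $s$, and we can diagonalize $\omega_{p_1}$ with respect to it. Let $\lambda$ be an eigenvalue, and put
$$M=p_1-\lambda p=(1-\lambda)p_1-\lambda p_2 .$$
Then $\omega_M^r$ vanishes at $s$. By \eqref{eq pencil}, we get $v(M)=0$, and so $\omega_M^r$ vanishes everywhere. Theorem \ref{rank} gives $\rk M<r<\rk p$. This is possible only if $\lambda\in\{0,1\}$.

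So all eigenvalues are $0$ or $1$. Since $\omega_{p_2}=\omega_p-\omega_{p_1}$, it follows that $\rk\omega_{p_1}+\rk\omega_{p_2}=r$. By Proposition \ref{rank nef}, this reads
$$\min\{r,\rk p_1\}+\min\{r,\rk p_2\}=r.$$
Both terms are positive, so both are less than $r$. Then $\rk p=\rk p_1+\rk p_2=r$, which contradicts $\rk p>r$.
\end{proof}

Compactness now makes the gap uniform in the projector.

\begin{cor}\label{uniform}
Assume that $X$ is non-anomalous. Then there exist $\epsilon>0$ and a dense Zariski open subset $U\subset S$ such that
$$\hh_p(x(s))\geq\epsilon\,\hfull(s)$$
for all $s\in U(\Qbar)$ and all projectors $p$ with $\rk p>r$ and $\rho(p)\geq2$.
\end{cor}

\begin{proof}
These projectors form a compact set, and they are all admissible. For each such $p$, let $\epsilon_p$ and $U_p$ be given by Theorem \ref{gap}. If $\|p'-p\|<\epsilon_p/2$, then Lemma \ref{heights}(1) gives
$$\hh_{p'}(x(s))\geq\hh_p(x(s))-\tfrac12\epsilon_p\,\hh(x(s))\geq\tfrac12\epsilon_p\,\hfull(s),\qquad s\in U_p(\Qbar).$$
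Finitely many of these balls cover the compact set. Take the intersection of the corresponding $U_p$ and the minimum of the corresponding $\epsilon_p/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor main}]
For the theorem, apply Corollary \ref{uniform} to the projectors $p_\CB$, and use \eqref{eq pB} and Lemma \ref{heights}(3). For the corollary, let $\codim\CB>\dim X$. If $\CA/\CB$ is not simple, then $\rho(\CA/\CB)\geq2$. If it is simple, the same holds by assumption.
\end{proof}

\section{Anomalous subvarieties and regulators}

It remains to prove Theorems \ref{main bounded} and \ref{regulator}.

\subsection{Points of bounded height}

We reduce an arbitrary real projector to an admissible one by passing to quotients. For a single projector, no bound on the height is needed.

\begin{prop}\label{gap general}
Assume that every simple quotient $\CA/\CB$ satisfies $d(\CB)=0$ or $d(\CB)\geq m(\CA/\CB)$. Let $p$ be any projector with $\rk p>r$. Then there is $\epsilon>0$ such that $\hh_p(x(s))\geq\epsilon$ generically.
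\end{prop}

\begin{proof}
We use induction on $r$. The case $r=0$ is Lemma \ref{heights}(4), so let $r\geq1$.

\medskip\noindent\emph{Case 1: $p$ is not admissible.}
Then there is $\CB$ with $d(\CB)<\min\{r,c_p(\CB)\}$. Let $S'$ be a smooth dense open subset of the closure of $\iota_\CB(S)$. It carries an abelian scheme $\CA'$ with a tautological section $x'$. After shrinking $S$, the pair $(\CA',x')$ pulls back to $(\CA/\CB,\ x\bmod\CB)$ under the dominant morphism $\iota_\CB:S\to S'$. It satisfies the assumptions of \S\ref{sec sections} and of the proposition, since these only involve the quotients of $\CA/\CB$.

Let $q$ be the orthogonal projector onto $(\ker p+\Lie\CB)^\perp$. This subspace is the kernel of $(1-p)+e_\CB$, so $q\in N$. As $\Lie\CB\subset\ker q$, the class $q$ is the pull-back of a semipositive real class on $\CA'$, of rank $c_p(\CB)$. Let $p'$ be the projector on $\CA'$ with the same kernel as this class. Then $\rk p'>\dim S'$ and $\dim S'<r$. Applying Lemma \ref{heights}(2) twice, we get constants $C,C'$ with
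$$\hh_{p'}(x'(\iota_\CB(s)))\leq C\,\hh_q(x(s))\leq C'\,\hh_p(x(s)).$$
The induction hypothesis finishes this case.

\medskip\noindent\emph{Case 2: $p$ is admissible.}
By Theorem \ref{gap}, it suffices to show that $\rho(p)\geq2$. Suppose instead that $N_p=\RR p$.

By Poincar\'e reducibility, $\CA$ is the sum of mutually orthogonal simple abelian subschemes $\CA_1,\dots,\CA_n$. Put
$$
\CB_i=\sum_{l\neq i}\CA_l,\qquad I=\{i: p\,e_{\CA_i}\neq0\},\qquad\CB_0=\sum_{i\notin I}\CA_i .
$$
Then $\Lie\CB_0\subset\ker p$, so $c_p(\CB_0)=\rk p>r$. Admissibility gives $d(\CB_0)=r>0$. The quotient $\CA/\CB_0$ is isogenous to the product of the $\CA/\CB_i$ over $i\in I$. Hence $d(\CB_i)>0$ for some $i\in I$. By assumption,
$$m(\CA/\CB_i)\leq d(\CB_i)\leq r .$$

Pulling back from $\CA/\CB_i$, we find semipositive classes $M_1,\dots,M_k\in N$ of rank at most $r$ whose sum has kernel $\Lie\CB_i$. Since $i\in I$, this kernel does not contain the image of $p$. So $pM_lp\neq0$ for some $l$. But $pM_lp\in N_p=\RR p$. Therefore $\rk p\leq\rk M_l\leq r$, a contradiction.
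\end{proof}

\begin{proof}[Proof of Theorem \ref{main bounded}]
For each projector $p$ with $\rk p>r$, let $\epsilon_p$ and $U_p$ be given by Proposition \ref{gap general}. Suppose that $s\in U_p(\Qbar)$ and $\hh(x(s))\leq H$. Then
$$\hh_{p'}(x(s))\geq\epsilon_p/2\qquad\text{whenever }\|p'-p\|<\epsilon_p/(2H).$$
Cover the compact set of projectors of rank greater than $r$ by finitely many such balls. Then apply the resulting bound to the projectors $p_\CB$, using Lemma \ref{heights}(3).
\end{proof}

\subsection{Eigenvalues of the height pairing}

\begin{proof}[Proof of Theorem \ref{regulator}]
Consider the section $x=(x_1,\dots,x_k)$ of $\CA^k$, with the product polarization. Every non-zero quotient of $\CA^k$ has a further quotient isogenous to a simple quotient of $\CA$. Hence $d(\CB)=r$ for every proper abelian subscheme $\CB\subset\CA^k$. In particular, the image of $x$ is non-anomalous.

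We prove (1). For a $j$-dimensional subspace $W\subset\RR^k$, let $\pi_W\in M_k(\RR)$ be the orthogonal projector onto $W$. It defines a projector
$$p_W=\pi_W\otimes1\in M_k(\RR)\otimes\End(\CA)=\End(\CA^k)\otimes\RR$$
of rank $jg>r$. The space $N_{p_W}$ contains all tensors $B\otimes M$, where $B$ is a symmetric endomorphism of $W$ and $M$ is a real class on $\CA$. So
$$\rho(p_W)\geq\frac{j(j+1)}2\,\rho(\CA)\geq2 .$$
By Corollary \ref{uniform}, there are $\epsilon$ and $U$, independent of $W$, such that $\hh_{p_W}(x(s))\geq\epsilon\,\hfull(s)$ on $U(\Qbar)$.

Given $s\in U(\Qbar)$, let $W$ be spanned by orthonormal eigenvectors for $\lambda_1(s),\dots,\lambda_j(s)$. Then
$$j\,\lambda_j(s)\geq\lambda_1(s)+\dots+\lambda_j(s)=\hh_{p_W}(x(s))\geq\epsilon\,(1+h_S(s)).$$

Part (2) follows from known results. Consider the section $(x_1,\dots,x_j)$ of $\CA^j$. As above, $d(\CB)=r\geq jg$ for every proper abelian subscheme $\CB\subset\CA^j$. By Gao \cite[Thm.~1.1]{Gao2}, the Betti map has generic real rank less than $2jg$ only if $d(\CB)<\codim\CB$ for some $\CB$. So the Betti map is a submersion on a dense open subset of $S(\CC)$. As in \cite[Prop.~2.1.1]{ACZ}, the points with rational Betti coordinates are then dense in $S(\CC)$.

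These are the points at which $x_1,\dots,x_j$ are all torsion. They form a countable union of closed subsets defined over $\Qbar$, so their $\Qbar$-points are Zariski dense in $S$. At each of them, $\lambda_j(s)=0$.
\end{proof}

\end{document}
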